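\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\hh}{\langle h\rangle}
\newcommand{\brak}[1]{\langle #1\rangle}

\title[Global smooth solutions without cutoff]{Global smooth solutions to the non-cutoff Boltzmann-Fermi-Dirac equation}
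\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the spatially inhomogeneous Boltzmann-Fermi-Dirac equation without angular cutoff has a unique global smooth solution on $\T^3\times\R^3$ for every Schwartz initial datum with values in $(0,1)$. No smallness or symmetry is assumed. The collision kernel is the weak coupling kernel of a smooth long-range potential, such as $(1+|x|^2)^{-p/2}$ with $1<p<2$. The exchange term is included, and the angular singularity may have any order $s\in(0,1)$.
\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the Boltzmann-Fermi-Dirac equation
\begin{equation}\label{BFD}
\partial_tf+v\cdot\nabla_xf=Q(f):=\int_{\R^3}\int_{\Sp}B\,\big[f'f_*'(1-f)(1-f_*)-ff_*(1-f')(1-f_*')\big]\,d\sigma\,dv_*,
\end{equation}
for $x\in\T^3$ and $v\in\R^3$. Here $f_*,f',f_*'$ are the values of $f(t,x,\cdot)$ at $v_*$ and at
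$$
v'=\frac{v+v_*}{2}+\frac{|v-v_*|}{2}\sigma,\qquad v_*'=\frac{v+v_*}{2}-\frac{|v-v_*|}{2}\sigma .
$$
The unknown is an occupation number, and so it obeys the Pauli bound $0\le f\le1$. For fermions that interact weakly through a radial potential $\phi$, the kernel is \cite{BCEP,ESY}
\begin{equation}\label{kernel}
B=\frac{|v-v_*|}{4}\Big(\hat\phi(v'-v)^2+\hat\phi(v_*'-v)^2-2\vartheta\,\hat\phi(v'-v)\hat\phi(v_*'-v)\Big),\qquad 0\le\vartheta\le1 .
\end{equation}
The last term describes exchange, and $\vartheta=1$ corresponds to spinless particles. We assume that $\hat\phi$ is real and radial, and that for some $s\in(0,1)$ and $c,h_0\in(0,1]$,
\begin{equation}\label{potential}
|\hat\phi(h)|\le C_m|h|^{-1-s}\hh^{-m}\quad\text{for all }m\ge0,\qquad |\hat\phi(h)|\ge c|h|^{-1-s}\quad\text{for }|h|\le h_0 .
\end{equation}
This describes a potential that is smooth at the origin and has a tail of size $|x|^{s-2}$. In terms of the deviation angle $\theta$, the kernel behaves like $|v-v_*|^{-1-2s}\theta^{-2-2s}$ as $\theta\to0$. It is not integrable on the sphere, and $Q$ is a quasilinear operator of order $2s$.

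For integrable kernels, global solutions of \eqref{BFD} go back to Dolbeault \cite{Dol}. More singular kernels have been treated in the framework of weak solutions \cite{Lions,Alex,Lu}. Smooth solutions near equilibrium or vacuum are constructed for hard spheres in \cite{OW}. Spatially homogeneous solutions are studied in \cite{LW}, and in \cite{HLP} for kernels of the form \eqref{kernel}. For the classical non-cutoff equation, global smooth solutions are known near equilibrium \cite{GS} and in the homogeneous case \cite{ISV}. For large inhomogeneous data regularity is conditional, either on bounds for the hydrodynamic fields \cite{IS22} or on a weighted $L^\infty$ bound \cite{GHS}.

More is known for the Landau-Fermi-Dirac equation with Coulomb potential, which is the grazing limit of \eqref{BFD}. Golding, Gualdani and Zamponi \cite{GGZ} proved that homogeneous solutions are globally smooth. Their idea is the starting point of this paper: the Pauli bound controls the coefficients from above, the absence of saturation makes the operator elliptic, and $L^2$ estimates then close. Golding and Henderson \cite{GH} recently obtained global smooth solutions in the inhomogeneous case, by propagating decay in velocity with a pointwise barrier. Theirs is the closest result to ours, and it does not treat the Boltzmann operator. We know of no earlier global regularity theorem for large solutions of \eqref{BFD} without cutoff, even in the homogeneous case.

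To explain the difficulty we rewrite $Q$. Put $h=v'-v$ and $w=v_*'-v$. Then $w\perp h$, $v_*=v+h+w$, and $\frac14|v-v_*|\,d\sigma\,dv_*=|h|^{-1}dw\,dh$, where $dw$ is the area measure on $h^\perp$. Define
$$
b(h)=\frac{2\hat\phi(h)^2}{|h|},\qquad \omega(h,w)=1-\frac{2\vartheta\,\hat\phi(h)\hat\phi(w)}{\hat\phi(h)^2+\hat\phi(w)^2}\in[0,2],\qquad \Theta(y,z)=y+z-2yz,
$$
with $\omega=1$ if the denominator vanishes. The bracket in \eqref{BFD} is symmetric in $h$ and $w$, and it equals $\frac12(f'-f)\Theta(f_*,f_*')+\frac12\Theta(f,f')(f_*'-f_*)$. Therefore
\begin{equation}\label{form}
Q(f)=\int_{\R^3}\big[(f'-f)K+\Theta(f,f')K_a\big]\,dh,
\end{equation}
where
\begin{equation}\label{coef}
K(v,v')=\frac{b(h)}2\int_{h^\perp}\omega\,\Theta(f_*,f_*')\,dw,\qquad K_a(v,v')=\frac{b(h)}2\int_{h^\perp}\omega\,(f_*'-f_*)\,dw .
\end{equation}
The kernel $K$ is symmetric in $(v,v')$, the kernel $K_a$ is antisymmetric, and the Pauli bound gives $|K_a|\le K$. They play the roles of the diffusion matrix $A[f(1-f)]$ and of the drift $\nabla a[f]$ in \cite{GGZ}.

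Two obstacles appear that have no counterpart in \cite{GGZ,GH}. First, $K$ is not even in $h$, and for $s\ge\frac12$ its first moment in $h$ has no evident bound in terms of the size of $f$. We therefore cannot evaluate the operator on a smooth barrier. Second, the factor $\Theta(f,f')$ spoils the cancellation in $K_a$ on which the classical regularity theory \cite{IS20,IS22} relies.

\subsection{Main Results}
Let $\cS$ be the Schwartz space on $\T^3\times\R^3$. A \emph{solution} on a time interval $I$ is a function $f\in C^1(I;\cS)$ that satisfies \eqref{BFD} and $0\le f\le1$. Our main theorem is the following.

\begin{theorem}\label{thm_main}
Assume \eqref{kernel} and \eqref{potential}. Let $f_{in}\in\cS$ satisfy $0<f_{in}<1$. Then \eqref{BFD} has exactly one solution on $[0,\infty)$ with $f(0)=f_{in}$. It belongs to $C^\infty([0,\infty);\cS)$ and satisfies $0<f<1$.
\end{theorem}

The Fourier transform of $\brak{x}^{-p}$ is a multiple of the Bessel kernel of order $p$. It behaves like $|h|^{p-3}$ at the origin and decays exponentially, so \eqref{potential} holds with $s=2-p$. Moreover, a quantum parameter is removed by the substitution $f\mapsto\eps f$, which only multiplies $B$ by a constant. We obtain:

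\begin{corollary}
Let $\phi(x)=\brak{x}^{-p}$ with $1<p<2$, let $\eps>0$, and replace every factor $1-f$ in \eqref{BFD} by $1-\eps f$. Each $f_{in}\in\cS$ with $0<f_{in}<\eps^{-1}$ generates a unique global solution in $C^\infty([0,\infty);\cS)$ with values in $(0,\eps^{-1})$.
\end{corollary}

The first half of the proof gives pointwise bounds, which exclude implosion, saturation and vacuum.

\begin{theorem}\label{thm_bounds}
Let $f$ be a solution on $[0,T)$, $T<\infty$, with $0<f_{in}<1$. For all $m,R>0$ there are positive constants $\theta,C_m,c_R$, depending also on $B$, $f_{in}$ and $T$, such that
$$
f\le1-\theta,\qquad f\le C_m\vv^{-m},\qquad f\ge c_R\ \text{ for }|v|\le R .
$$
\end{theorem}

We first propagate weighted $L^2$ norms. As in \cite{GGZ}, the cubic drift term can be integrated exactly. Here this leaves a remainder, but the Pauli bound shows that the remainder consumes at most two thirds of the dissipation. We then pass from $L^2$ to $L^\infty$ by a De Giorgi iteration. No lower bound on the density $\rho=\int f\,dv$ is available at that stage, and none is needed: where $\rho$ is small, the error terms are small like a power of $\rho$, and elsewhere the operator is elliptic. The constants are polynomial in the unknown decay norm, which lets us close the estimate.

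In the second half we note that $K_a$ is a difference of Radon transforms, and so gains half a derivative. We can then apply the H\"older estimate of \cite{IS20} with the drift as a source. Finally, energy estimates along the vector fields $\partial_{v_i}+(t-t_0)\partial_{x_i}$ lead from there to smoothness, without Schauder theory.

Several tools come from earlier work. Lemma \ref{lem_upper} is a form of the cancellation lemma of \cite{ADVW}, and Lemma \ref{lem_avg} follows the method of \cite{DLM}. De Giorgi iterations for kinetic equations were developed in \cite{GIMV,IS20,AMSY}. The use of a set of nondegenerate directions comes from \cite{Sil}, and the change of variables in Section \ref{sec_holder} is adapted from \cite{IS22}. The vector fields above are classical; see \cite{CLN} for their use in a collisional problem.

\begin{remark}
The decay of $\hat\phi$ at infinity is essential in Step 1 of Section \ref{sec_bounds}. We do not treat the pure power laws $\phi=|x|^{-p}$, or the kernels $|v-v_*|^\gamma\,\mathrm b(\cos\theta)$. Our bounds are not uniform as $t\to\infty$ or as $\eps\to0$.
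\end{remark}

\subsection{Notations}
\begin{itemize}
\item We set $\cT=\partial_t+v\cdot\nabla_x$, $\vv=(1+|v|^2)^{1/2}$ and $\hat h=h/|h|$.
\item For a function of $v$ we write $u'=u(v+h)$, $\delta u=u'-u$ and $\bar u=\frac12(u+u')$. Double integrals that involve $K$ or $K_a$ are taken in $dv\,dh$.
\item The Radon transform $\cR u(\sigma,p)$ is the integral of $u$ over the plane $\{z\cdot\sigma=p\}$.
\item We write $\rho=\int f\,dv$ and $a_j(v)=\int f(z)|v-z|^{-j}dz$ for $j=1,2$.
\item The norm $\|u\|_{C^2}$ is the largest supremum of a derivative of order at most two.
\item $A\lesssim A'$ means $A\le CA'$. The constant may always depend on the kernel and on exponents. Other dependences are stated in each section.
\end{itemize}

Section \ref{sec_coef} contains the estimates on $K$ and $K_a$. Theorem \ref{thm_bounds} is proved in Section \ref{sec_bounds}, derivatives are bounded in Section \ref{sec_reg}, and Theorem \ref{thm_main} is proved in Section \ref{sec_ex}.

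\section{Coefficient Bounds}\label{sec_coef}
In this section $f=f(v)$ is a Schwartz function with $0\le f\le1$. Let $Q_\nu$ be the operator obtained by replacing $b$ with $b\mathbf 1_{|h|>\nu}$. With $F=f(1-f)$, formula \eqref{form} can be rearranged as
\begin{multline}\label{regular}
Q(f)=\int b\int_{h^\perp}\omega\,\Big[F(v+w)\,\delta f(v)-F(v)\,\delta f(v+w)\\
+\big(f(v)-f(v+w)\big)\,\delta f(v)\,\delta f(v+w)\Big]\,dw\,dh .
\end{multline}
Since $b$ and $\omega$ are even in $h$, the differences in the first two terms may be replaced by symmetric second differences. Hence $Q$ is a continuous polynomial map on $\cS$, and $Q_\nu\to Q$ uniformly on bounded sets. \emph{Every estimate of this section holds with $b\mathbf 1_{|h|>\nu}$ in place of $b$, uniformly in $\nu$.} Whenever we estimate an integral of $Q(f)$, we compute with $\nu>0$ and then let $\nu\to0$.

We have $|1-\omega|\le2|\hat\phi(w)|/|\hat\phi(h)|$. Consequently
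\begin{equation}\label{omega}
b\,|1-\omega|\le\frac{4|\hat\phi(h)\hat\phi(w)|}{|h|},\qquad |1-\omega|\lesssim|h|^{1+s}|\hat\phi(w)|\lesssim\Big(\frac{|h|}{|w|}\Big)^{1+s}\quad\text{if }|h|\le h_0 .
\end{equation}
Note that $\hat\phi$ is integrable on planes through the origin, because $s<1$. We split $K_a=K_a^0+K_a^1$, where $K_a^0$ is obtained by setting $\omega=1$.

\begin{lemma}[Upper bounds]\label{lem_upper}
Let $\varsigma=(1-s)/3$. Then $a_1\lesssim\rho^{2/3}$, $a_2\lesssim\rho^{1/3}$, and for every $n$,
$$
\int|h|^2\hh^nK\,dh\lesssim a_1,\qquad \Big|\int K_a\,dh\Big|\lesssim\min(1,\rho^\varsigma),\qquad \Big|\int hK_a\,dh\Big|\lesssim a_2+\min(1,\rho^\varsigma).
$$
\end{lemma}
\begin{proof}
The bounds on $a_1,a_2$ follow from $f\le1$ by rearrangement. Integrating over the sphere first, we find for $r\ge0$ that
\begin{equation}\label{sphere}
\begin{aligned}
\int_{\Sp}\cR f(\sigma,\sigma\cdot v+r)\,d\sigma&=2\pi\int_{|z|>r}\frac{f(v+z)}{|z|}\,dz,\\
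\int_{\Sp}\sigma\,\cR f(\sigma,\sigma\cdot v+r)\,d\sigma&=2\pi r\int_{|z|>r}\frac{z\,f(v+z)}{|z|^3}\,dz .
\end{aligned}
\end{equation}
The first identity gives the bound on $K$, since $\Theta(f_*,f_*')\le f_*+f_*'$. It also gives
$$
0\le\int K_a^0\,dh=\pi\int_0^\infty r^2b(r)\int_{|z|<r}\frac{f(v+z)}{|z|}\,dz\,dr\lesssim\int_0^\infty r^2b(r)\min(r^2,\rho^{2/3})\,dr\lesssim\min(1,\rho^{2\varsigma}).
$$
The second identity gives $|\int hK_a^0\,dh|\lesssim a_2\int r^4b(r)\,dr\lesssim a_2$.

For the exchange part, rearrangement in the plane yields
$$
\int_{h^\perp}|\hat\phi(w)|(f_*+f_*')\,dw\lesssim\min\Big(1,\Big(\int_{h^\perp}(f_*+f_*')\,dw\Big)^{\frac{1-s}2}\Big).
$$
By \eqref{omega}, \eqref{sphere} and Jensen's inequality on the sphere, $\int\hh|K_a^1|\,dh\lesssim\min(1,a_1^{(1-s)/2})\lesssim\min(1,\rho^\varsigma)$.
\end{proof}

The next lemma expresses that the drift is of lower order. Put $I_G(v,h)=\int_{h^\perp}\omega\,(G_*'-G_*)\,dw$, so that $K_a=\frac12bI_f$.

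\begin{lemma}[Smoothing in the drift]\label{lem_radon}
For every $v$ and every Schwartz function $G$,
\begin{align}
\int_{\Sp}|I_f(v,r\sigma)|\,d\sigma&\lesssim(1+\rho)\,r^{1/2},&&0<r\le h_0,\label{radon1}\\
\int_{\Sp}\int_{\R^3}\vv^{-3}|I_G(v,r\sigma)|^2\,dv\,d\sigma&\lesssim r^2\|\vv^3G\|_{L^2}^2,&&r>0.\label{radon2}
\end{align}
\end{lemma}
\begin{proof}
The Fourier transform of $\cR G(\sigma,\cdot)$ is the restriction of $\hat G$ to the line $\R\sigma$. Plancherel's theorem therefore gives $\int_{\Sp}\int_\R|\partial_p\cR G|^2\,dp\,d\sigma=C\|G\|_{L^2}^2$.

Suppose first that $\omega=1$. Then $I_G=-\int_0^r\partial_p\cR G(\sigma,\sigma\cdot v+p)\,dp$. The Cauchy-Schwarz inequality and $\|f\|_{L^2}^2\le\rho$ give \eqref{radon1}. We also get \eqref{radon2}, because the integrals of $\vv^{-3}$ over planes are uniformly bounded.

For $r\le h_0$, \eqref{omega} shows that the contribution of $\omega-1$ is at most $Cr^{1+s}\int_{h^\perp}|\hat\phi(w)|(|G_*|+|G_*'|)\,dw$. Its $L^\infty_v$ and $L^2_v$ norms are bounded by $Cr^{1+s}$ times those of $G$. For $r>h_0$, \eqref{radon2} follows from $(\cR|G|)^2\lesssim\cR(\vv^6G^2)$.
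\end{proof}

\begin{lemma}[Ellipticity]\label{lem_lower}
If $f\le1-\theta$, then
\begin{equation}\label{Klower}
K\ge\frac\theta4\,b(h)\big(\cR f(\hat h,\hat h\cdot v)-C|h|^2\big)\qquad\text{for }|h|\le h_0 .
\end{equation}
Suppose also that $f\ge\theta$ on $B_5$. Then there is $h_1\in(0,h_0]$ such that
\begin{equation}\label{cone}
K\gtrsim b(h)\qquad\text{whenever }|h|\le h_1\text{ and }|\hat h\cdot v|\le3 .
\end{equation}
Moreover, for all $n$ and all Schwartz functions $G$,
\begin{equation}\label{coercive}
\int b\,\hh^n\|\delta G\|_{L^2}^2\,dh\lesssim\iint\vv^3(\delta G)^2K+\int\vv^3G^2\,dv .
\end{equation}
Here $h_1$ and the constants depend on $\theta$.
\end{lemma}
\begin{proof}
We have $\Theta(f_*,f_*')\ge f_*'(1-f_*)\ge\theta f_*'$. By \eqref{omega}, $\omega\ge\frac12$ outside a disc $|w|\le C|h|$. This proves \eqref{Klower}. A plane within distance $3$ of the origin meets $B_5$ in a disc of radius at least $4$, which proves \eqref{cone}.

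For a unit vector $e$ and $0<d\le\frac12$ we claim that
\begin{equation}\label{band}
\int_{|\sigma\cdot e|\le d}(1-\cos\sigma\cdot\xi)\,d\sigma\gtrsim d^3\min(1,|\xi|^2)\gtrsim d^3\int_{\Sp}(1-\cos\sigma\cdot\xi)\,d\sigma .
\end{equation}
The left side equals $2\pi\int_{-d}^d\big(1-\cos(z\xi_\parallel)J_0(\sqrt{1-z^2}\,|\xi_\perp|)\big)dz$, where $J_0$ is the Bessel function and the components of $\xi$ refer to $e$. The claim follows from $1-|J_0(y)|\gtrsim\min(1,y^2)$ and $\int_{-d}^d(1-|\cos z\xi_\parallel|)\,dz\gtrsim d\min(1,d^2\xi_\parallel^2)$.

Take $\chi\in C_c^\infty(B_1)$ with $\int\chi^2=1$, and let $\chi_y=\chi(\cdot-y)$. Plancherel's theorem and \eqref{band}, used on each sphere $|h|=r$, give
$$
\int_{|h|\le h_1}b\,\|\delta(\chi_yG)\|_{L^2}^2\,dh\lesssim\brak{y}^3\int_{|h|\le h_1,\ |\hat h\cdot y|\le1}b\,\|\delta(\chi_yG)\|_{L^2}^2\,dh .
$$
Write $\delta(\chi_yG)=\chi_y\delta G+G'\delta\chi_y$ on both sides. On the right, \eqref{cone} applies for $v$ in the support of $\chi_y$. Now integrate in $y$. The terms with $\delta\chi_y$ are bounded by $C\int\vv^3G^2$, and so is the part $|h|>h_1$ of \eqref{coercive}.
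\end{proof}

We now freeze $K$ and $K_a$, and define for other functions $g,u$ and for $\iota\in\{0,1\}$
\begin{align*}
\cQ(g)&=\int\big[\delta g\,K+\Theta(g,g')K_a\big]dh,\\
\cL_{g,\iota}u&=\int\Big[\delta u\,K+\big((1-2g')u+(1-2g)u'-2\iota uu'\big)K_a\Big]dh .
\end{align*}
Thus $Q(f)=\cQ(f)$ and $\cL_{g,1}u=\cQ(g+u)-\cQ(g)$, while $\cL_{g,0}$ is the linearization of $\cQ$ at $g$. We can also write
\begin{equation}\label{nondiv}
\cQ(g)=\int\delta g\,\big(K+(1-2g)K_a\big)\,dh+2g(1-g)\int K_a\,dh .
\end{equation}
The kernel in the first integral is nonnegative at each $v$ where $0\le g(v)\le1$. The functions $\max(f,g)$ and $\min(f,g)$ touch $f$ from above and from below, respectively. It follows that
\begin{equation}\label{monotone}
u\,Q(f)\le u\,\cL_{g,1}u+u\,\cQ(g)\qquad\text{for }u=\max(f-g,0)\text{ and for }u=\min(f-g,0).
\end{equation}

\begin{lemma}[Energy inequality]\label{lem_energy}
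Let either $\psi=\vv^k$ with $k\in\R$ and $q=\vv^{-1}$, or $\psi\ge1$ with $\|\psi\|_{C^2}\le3$, $k=0$ and $q=1$. Let $g,u$ be bounded, with $\int\psi u^2<\infty$. If $\iota=1$, assume that $u$ has constant sign and $|u|\le1$. Then
$$
\int\psi u\,\cL_{g,\iota}u\,dv\le-\frac1{12}\iint\bar\psi\,(\delta u)^2K+C\int\psi u^2(\Gamma+\Gamma_g)\,dv,
$$
where $C$ depends on $k$ and $\|g\|_{L^\infty}$, and
$$
\Gamma=q^2a_1+q\Big|\int hK_a\,dh\Big|+\Big|\int K_a\,dh\Big|,\qquad \Gamma_g=\int\hh^{|k|}(\delta g)^2K\,dh+\Big|\int\delta g\,K_a\,dh\Big| .
$$
\end{lemma}
\begin{proof}
The integrand of $\cL_{g,\iota}u$ is
$$
J=\delta u\,K+\Big(2\bar u(1-2\bar g)+\delta u\,\delta g-2\iota\bar u^2+\frac\iota2(\delta u)^2\Big)K_a .
$$
It is antisymmetric in $(v,v')$, so the integral to be estimated is $-\frac12\iint\delta(\psi u)J$. We use
$$
\delta(\psi u)=\bar\psi\,\delta u+\bar u\,\delta\psi,\qquad 2\bar u\,\delta u=\delta(u^2),\qquad \bar u^2\delta u=\tfrac13\delta(u^3)-\tfrac1{12}(\delta u)^3,
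$$
and obtain
\begin{multline*}
\delta(\psi u)J=\bar\psi(\delta u)^2\Big(K+\frac23\iota\,\delta u\,K_a\Big)+E\\
+\Big\{\bar\psi(1-2\bar g)\,\delta(u^2)-\frac23\iota\bar\psi\,\delta(u^3)+2\delta\psi\big((1-2\bar g)\overline{u^2}-\iota\overline{u^3}\big)\Big\}K_a .
\end{multline*}
Here $|E|\lesssim|\delta u|\,(|u|+|u'|)\,(|\delta\psi|+\bar\psi|\delta g|)K$, because $|K_a|\le K$.

Since $\iota|\delta u|\le1$, the first term is at least $\frac13\bar\psi(\delta u)^2K$. By Young's inequality and symmetry,
$$
\iint|E|\le\frac16\iint\bar\psi(\delta u)^2K+C\int u^2\int\Big(\frac{(\delta\psi)^2}{\bar\psi}+\bar\psi(\delta g)^2\Big)K\,dh\,dv .
$$
In the term with braces we exchange $v$ and $v'$, so that $u$ is always evaluated at $v$. We then expand $\bar\psi=\psi+\frac12\delta\psi$ and $1-2\bar g=1-2g-\delta g$. The result is bounded by
$$
C\int u^2\Big(\psi\Big|\int K_a\,dh\Big|+\Big|\int\delta\psi\,K_a\,dh\Big|+\psi\Big|\int\delta g\,K_a\,dh\Big|+\int|\delta\psi\,\delta g|\,K\,dh\Big)dv .
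$$
Finally, we have $\frac12\psi\le\bar\psi\lesssim\hh^{|k|}\psi$ and
$$
|\delta\psi|\lesssim q|h|\hh^{|k|+2}\psi,\qquad|\delta\psi-h\cdot\nabla\psi|\lesssim q^2|h|^2\hh^{|k|+2}\psi .
$$
Together with the first bound of Lemma \ref{lem_upper}, these complete the proof.
\end{proof}

\section{Pointwise bounds}\label{sec_bounds}
Let $f$ be as in Theorem \ref{thm_bounds}. We fix $T'<T$ and work on $[0,T']$. Constants may depend on $f_{in}$ and $T$, but not on $T'$. The proof has four steps. In the first we obtain the following bounds, which also hold for the equation with $Q_\nu$, uniformly in $\nu$.

\begin{proposition}\label{prop_moments}
There is $\theta>0$ such that $f\le1-\theta$. For every $k\ge2$, $\iint\vv^kf^2\,dx\,dv\le C_k$.
\end{proposition}

In the second and third steps we show that $f$ can cross a smooth profile only slightly if it does so on a set of small measure. Let
$$
\Lambda=1+\sup_{t\le T',\,x,\,v}\vv^4f .
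$$
This number is finite, but we do not yet control it.

\begin{proposition}\label{prop_DG}
There is $\eta>0$, depending only on $s$, with the following property. Let $0<\kappa\le1$, and let $g=g(v)$ satisfy $\|g\|_{C^2}\le L\kappa$. Let $u$ be either $(f-g)_+$ or $(g-f)_+$. Assume that $u\le\kappa$, and that $u$ vanishes for $t=0$ and for $|v-v_0|\ge R$. Then
$$
\sup u\le C\kappa\,\Lambda\brak{v_0}\,\big|\{(t,x,v):u>0\}\big|^\eta,
$$
where $C$ depends on $L$ and $R$, but not on $\kappa$, $v_0$ or $\Lambda$.
\end{proposition}

In the fourth step we combine the two propositions.

\subsection{Step 1: Saturation and moments}
\begin{proof}[Proof of Proposition \ref{prop_moments}]
At a point where $f(t)$ attains its maximum, \eqref{nondiv} and Lemma \ref{lem_upper} give $\partial_tf\le C(1-f)$. Hence $1-\max f(t)\ge e^{-Ct}(1-\max f_{in})>0$.

Next fix $(t,x)$, and put $X=\int\vv^kf^2\,dv$ and $R=X^{1/(k+3)}$. For $r\ge R$ the Cauchy-Schwarz inequality gives $\int_{|z|>r}f(z)|z|^{-1}dz\lesssim X^{1/2}r^{(1-k)/2}\le r^2$. We use this with $r=\max(2\vv,R)$, and we use $f\le1$ for $|z|\le r$. We get $a_j(v)\lesssim\max(\vv,R)^{3-j}$ for $j=1,2$. For the weight $\psi=\vv^k$, this means $\Gamma\lesssim1+R^2\vv^{-2}\mathbf 1_{\vv<R}$. Lemma \ref{lem_energy} with $g=0$, $\iota=1$ and $u=f$, together with the Pauli bound, now yields
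$$
\int\vv^kf\,Q(f)\,dv\lesssim X+R^2\int_{\vv<R}\vv^{k-2}\,dv\lesssim X .
$$
Integrate in $x$ and apply Gronwall's inequality.
\end{proof}

\subsection{Step 2: An averaging estimate}
\begin{lemma}\label{lem_avg}
Let $U\in C^1([0,T']\times\T^3\times\R^3)$ satisfy $0\le U\le1$, and let it vanish for $t=0$ and for $|v-v_0|\ge R$. Suppose that
$$
\Big|\int\zeta\,\cT U\,dv\Big|\le\|\zeta\|_{C^2}\,e(t,x)\quad\text{for all }\zeta=\zeta(v),\qquad \sup_t\|U(t)\|_{L^1}+\|e\|_{L^1}\le\mu .
$$
Then $\big|\{(t,x):\int U\,dv>\lambda\}\big|\le C_R\,\lambda^{-3}\mu^{37/36}$ for $0<\lambda\le1$.
\end{lemma}
\begin{proof}
Extend $U$, $\cT U$ and $e$ by zero outside $[0,T']$, and let $V=\int U\,dv$. For $t\le T'$ and $\beta>0$,
$$
V(t,x)=\int_0^\infty e^{-\beta\tau}\int(\beta U+\cT U)(t-\tau,x-\tau v,v)\,dv\,d\tau .
$$
Apply the Littlewood-Paley projection in $x$ to frequencies $|\xi|\sim2^j$, $j\ge1$, and choose $\beta=2^{11j/12}$. The projection is a convolution with $2^{3j}\varphi(2^jx)$, where $\varphi$ is a Schwartz function.

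The Fourier transform in $(t,x)$ of the term with $\beta U$ is $\int\beta(\beta+i(\xi_0+\xi\cdot v))^{-1}\hat U\,dv$. The square of the multiplier has integral at most $C\beta/|\xi|$ over $B_R(v_0)$. Hence the projection of this term has $L^2$ norm at most $C2^{-j/24}\mu^{1/2}$.

In the other term, $\cT U$ is tested against $\zeta_y(v)=\chi(v)2^{3j}\varphi(2^j(y-\tau v))$, where $\chi$ is a cutoff equal to $1$ on $B_R(v_0)$. We have $\int_{\R^3}\|\zeta_y\|_{C^2}\,dy\lesssim(1+2^j\tau)^5$. Hence the projection of this term has $L^1$ norm at most $C\beta^{-6}2^{5j}\mu=C2^{-j/2}\mu$.

The part of $V$ with frequencies $|\xi|\lesssim2^J$ is bounded by $C2^{3J}\mu$. Let $J\ge0$ be the largest integer for which this is at most $\lambda/3$. Summing over $j>J$ and using Chebyshev's inequality, we find
$$
|\{V>\lambda\}|\lesssim\lambda^{-2}2^{-J/12}\mu\lesssim\lambda^{-2}(\mu/\lambda)^{1/36}\mu .
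$$
If there is no such $J$, then $\mu\gtrsim\lambda$, and the trivial bound $|\{V>\lambda\}|\lesssim\mu/\lambda$ suffices.
\end{proof}

\subsection{Step 3: De Giorgi iteration without a lower bound on the density}
\begin{proof}[Proof of Proposition \ref{prop_DG}]
Fix $d\in(0,1]$. Put $M=\Lambda\brak{v_0}$ and $d_\ell=2^{-\ell-1}d$, and define
$$
u_\ell=\big(u-\kappa d(1-2^{-\ell})\big)_+,\qquad U_\ell=\frac{u_\ell^2}{\kappa^2},\qquad \mathfrak a_\ell(t,x)=\min(\rho,1)^\varsigma\,|\{v:u_\ell>0\}|,\qquad A_\ell=\iint\mathfrak a_\ell\,dx\,dt .
$$
The sequence $A_\ell$ is nonincreasing, and $u_\ell>\kappa d_\ell$ wherever $u_{\ell+1}>0$.

\emph{Energy estimate.} Up to its sign, $u_\ell$ is one of the truncations in \eqref{monotone}, for a profile $g_\ell$ that differs from $g$ by a constant of size at most $\kappa$. Let $\psi\ge1$ and $\|\psi\|_{C^2}\le3$. Since $\rho\lesssim\Lambda$, Lemma \ref{lem_upper} and Taylor's formula give
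$$
\Gamma+\Gamma_{g_\ell}+\kappa^{-2}\int(\delta g)^2K\,dh+\kappa^{-1}\Big|\int\Theta(g_\ell,g_\ell')K_a\,dh\Big|\lesssim\Lambda\min(\rho,1)^\varsigma .
$$
The remaining part of $\int\psi u_\ell\cQ(g_\ell)\,dv$ is $-\frac12\iint\delta(\psi u_\ell)\,\delta g\,K$. Its integrand vanishes unless $u_\ell>0$ or $u_\ell'>0$. By Young's inequality, its absolute value is at most $\frac1{24}\iint\bar\psi(\delta u_\ell)^2K+C\kappa^2\Lambda\mathfrak a_\ell$. Thus \eqref{monotone} and Lemma \ref{lem_energy} give, at every $(t,x)$,
\begin{equation}\label{local}
\int\psi\,\cT U_\ell\,dv+\frac1{12\kappa^2}\iint(\delta u_\ell)^2K\le C\Lambda\mathfrak a_\ell .
\end{equation}
Taking $\psi=1$ and integrating, we obtain
\begin{equation}\label{energyDG}
\sup_t\|U_\ell(t)\|_{L^1}+\kappa^{-2}\int_0^{T'}\!\!\int_{\T^3}\iint(\delta u_\ell)^2K\lesssim\Lambda A_\ell .
\end{equation}
Now take $\psi=2\pm\zeta$ with $\|\zeta\|_{C^2}\le1$. Then \eqref{local} gives
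$$
\Big|\int\zeta\,\cT U_\ell\,dv\Big|\le e:=C\Lambda\mathfrak a_\ell-2\int\cT U_\ell\,dv .
$$
In particular $e\ge0$, and $\|e\|_{L^1}\le C\Lambda A_\ell$ because $U_\ell(0)=0$. So Lemma \ref{lem_avg} applies to $U_\ell$ with $\mu=C\Lambda A_\ell$.

\emph{Ellipticity where the density is not small.} Let $\tau\in(0,1]$, and suppose that $\rho(t,x)>\tau$. At least half of the mass lies in a ball of radius $C\Lambda/\tau$ about the origin. Hence $a_1(v)\gtrsim\tau^2/M$ on $B_R(v_0)$. We also have $\cR f\lesssim\Lambda$. Set $\epsilon=c\tau^2/M^2$ with $c$ small. By \eqref{sphere}, for each $v\in B_R(v_0)$ the directions $\sigma$ with $\cR f(\sigma,\sigma\cdot v)\ge\epsilon$ form a set of area at least $\epsilon$.

Let $0<r\le c'\epsilon$ with $c'$ small. By \eqref{Klower}, $K\gtrsim\epsilon r^{-3-2s}$ on a set of $h$ of volume at least $\epsilon r^3/3$. Suppose in addition that
$$
\int U_\ell\,dv\le\lambda:=d_\ell^2\epsilon r^3/24 .
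$$
Then $|\{v:u_\ell>\kappa d_\ell/2\}|\le\epsilon r^3/6$. Therefore, at each $v$ where $u_{\ell+1}>0$,
\begin{equation}\label{gain}
\kappa^{-2}\int(\delta u_\ell)^2K\,dh\gtrsim d_\ell^2\epsilon^2r^{-2s}.
\end{equation}

\emph{Iteration.} We split the integral $A_{\ell+1}$ into three parts. Where $\rho\le\tau$ we use Chebyshev's inequality and \eqref{energyDG}. Where $\rho>\tau$ and $\int U_\ell\,dv\le\lambda$ we use \eqref{gain} and \eqref{energyDG}. On the rest we use Lemma \ref{lem_avg}. This gives
$$
A_{\ell+1}\lesssim\big(\tau^\varsigma+\epsilon^{-2}r^{2s}\big)d_\ell^{-2}\Lambda A_\ell+\big(d_\ell^2\epsilon r^3\big)^{-3}(\Lambda A_\ell)^{37/36}.
$$
If $0<A_\ell\le1$, choose $r=c'\epsilon A_\ell^{1/648}$ and $\tau=A_\ell^{s/4000}$. We obtain
$$
A_{\ell+1}\le C(M/d_\ell)^{26}A_\ell^{1+\eta_1}
$$
for some $\eta_1=\eta_1(s)>0$. By the usual lemma on such recursions, $A_\ell\to0$ provided that $A_0\le c(d/M)^{26/\eta_1}$. In that case \eqref{energyDG} shows that $u\le\kappa d$.

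Since $A_0\le|\{u>0\}|$, we may take $d=CM|\{u>0\}|^\eta$ with $\eta=\eta_1/26$. If this number exceeds $1$, the claim follows from $u\le\kappa$.
\end{proof}

\subsection{Step 4: Proof of Theorem \ref{thm_bounds}}
The bound $f\le1-\theta$ is part of Proposition \ref{prop_moments}.

\emph{Decay.} Fix $m$ and $v_0$. Take $\chi\in C_c^\infty(B_1;[0,1])$ with $\chi(0)=1$, and let
$$
\lambda=\brak{v_0}^{-m}+\sup_{\T^3\times B_1(v_0)}f_{in},\qquad g=\lambda+1-\chi(v-v_0).
$$
The function $u=(f-g)_+$ satisfies the hypotheses of Proposition \ref{prop_DG} with $\kappa=R=1$. By Proposition \ref{prop_moments}, $|\{u>0\}|\le C_k\brak{v_0}^{2m-k}$ for every $k$. Choosing $k$ large, we get $f(t,x,v_0)\le C_m\Lambda\brak{v_0}^{-m}$. With $m=8$, the Pauli bound gives $f\le f^{1/2}\lesssim\Lambda^{1/2}\vv^{-4}$. Hence $\Lambda\lesssim1$, and the decay estimate follows for all $m$.

\emph{Lower bound.} Now $\rho\lesssim1$, so that $\Gamma\lesssim1$. Let $\kappa_0\in(0,1)$ and $g(t)=\kappa_0e^{-C_1t}$, where $C_1\ge2\sup|\int K_a\,dh|$. By \eqref{nondiv}, $\cQ(g)\ge\partial_tg$. We apply \eqref{monotone} and Lemma \ref{lem_energy} to $u=\min(f-g,0)$ with $\psi=\vv^{-4}$. Gronwall's inequality gives
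$$
\iint\vv^{-4}(g-f)_+^2\,dx\,dv\lesssim\kappa_0^2\iint_{\{f_{in}<\kappa_0\}}\vv^{-4}\,dx\,dv .
$$
Put $\kappa=\frac12\kappa_0e^{-C_1T}$. Since $f_{in}>0$, the measure of $\{(t,x,v):f<\kappa,\ |v|<2R\}$ tends to $0$ as $\kappa_0\to0$, uniformly in $T'$.

Take $\chi\in C_c^\infty(B_{2R};[0,1])$ equal to $1$ on $B_R$. For small $\kappa_0$ the function $(\kappa\chi-f)_+$ vanishes at $t=0$, and Proposition \ref{prop_DG} shows that it is at most $\kappa/2$. Hence $f\ge\kappa/2$ for $|v|\le R$. \qed

\section{Regularity}\label{sec_reg}
The aim of this section is the following a priori estimate.

\begin{proposition}\label{prop_reg}
A solution as in Theorem \ref{thm_bounds} is bounded in $\cS$ on $[0,T)$.
\end{proposition}

Throughout the section we use the bounds
\begin{equation}\label{standing}
0\le f\le1-\theta,\qquad f\ge\theta\ \text{ for }|v|\le5,\qquad f\le C_m\vv^{-m}\ \text{ for all }m,
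\end{equation}
and constants may depend on $\theta$, on the $C_m$ and on $T$. Norms are taken in $(x,v)$. For an integer $k\ge1$ set
$$
\varpi(h)=\|\vv^{9k}\delta f\|_{L^\infty},\qquad S_k(t)^2=1+\int b\,\hh^{15}\varpi(h)^2\,dh .
$$
The quantity $S_k$ measures $s$ derivatives in velocity. We first show that it controls all derivatives. We then show that it grows more slowly than scaling would suggest.

\subsection{Energy estimates for derivatives}
\begin{lemma}\label{lem_Z}
Let $f$ satisfy \eqref{standing} and solve the equation with $Q$ or with $Q_\nu$. Let $Z=\partial_{x_i}$, or let $Z=\partial_{v_i}+(t-t_*)\partial_{x_i}$ with $0\le t_*\le T$. Put
$$
G=Z^kf,\qquad X^2=1+\|\vv^3G\|_{L^2}^2,\qquad D^2=\int b\,\hh^{15}\|\delta G\|_{L^2}^2\,dh .
$$
Then $\frac d{dt}X^2+cD^2\le CS_k^2X^2$, with constants independent of $\nu$ and $t_*$.
\end{lemma}
\begin{proof}
We need a weighted interpolation inequality. For $0\le j<k$ and $p_j=2k/j$,
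\begin{equation}\label{GN}
\|\vv^9Z^jy\|_{L^{p_j}}\lesssim\|\vv^{9k}y\|_{L^\infty}^{1-j/k}\big(\|Z^ky\|_{L^2}+\|y\|_{L^2}\big)^{j/k}.
\end{equation}
To prove it for $j\ge1$, apply the Gagliardo-Nirenberg inequality on $[0,1]$ to $\lambda\mapsto y(z+\lambda Z)$, where $z=(x,v)$. Raise it to the power $p_j$, multiply by $\vv^{9p_j}$ and integrate in $z$. The weight is comparable to a constant on each segment, and $9p_j\le9k(p_j-2)$.

The field $Z$ commutes with $\cT$, and $b\omega$ does not depend on $(x,v)$. Leibniz' rule in \eqref{form} therefore gives $\cT G=\cL_{f,0}G+\int J\,dh$. Here $J$ is antisymmetric in $(v,v')$, and it is a finite linear combination of terms $b\int_{h^\perp}\omega P\,dw$, where $P$ has one of the following forms:
\begin{enumerate}
\item[(I)] $\delta Z^jf\cdot Z^{k-j}\Theta(f_*,f_*')$, with $0\le j<k$;
\item[(II)] $Z^j(f_*'-f_*)\cdot Z^{k-j}\Theta(f,f')$, with $0\le j<k$, where for $j=0$ the terms containing $G$ or $G'$ are omitted;
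\item[(III)] $(G_*'-G_*)\,\Theta(f,f')$.
\end{enumerate}

Let $\psi=\vv^6$. By \eqref{standing}, $K\lesssim b$ and $|K_a|\lesssim b\varpi$, so that $\Gamma+\Gamma_f\lesssim S_k^2$. Lemma \ref{lem_energy} and \eqref{coercive} give
$$
\iint\psi G\,\cL_{f,0}G\,dv\,dx\le-cD^2+CS_k^2X^2 .
$$
For the remainder we use antisymmetry and the bound $|\delta(\psi G)|\lesssim\vv^6\hh^6(|\delta G|+|h||G|)$. Its contribution is at most
\begin{equation}\label{rem}
C\sum_P\int b\,\hh^6\big(\|\delta G\|_{L^2}+|h|X\big)\Big\|\vv^6\int_{h^\perp}\omega P\,dw\Big\|_{L^2}dh .
\end{equation}

In cases (I) and (II) we fix $w$ and use $\vv^6\lesssim\brak{w}^{-3}\vv^9\brak{v+w}^3$. We apply H\"older's inequality in $(x,v)$, placing a factor with $l$ derivatives in $L^{p_l}$. Then we use \eqref{GN} for $y=f$ and for $y=\delta f$. The only undifferenced factors with $k$ derivatives are the starred ones in (I). They carry the weight $\brak{v+w}^3$, and so are controlled by $\hh^3X$. Since $\brak{w}^{-3}$ is integrable on $h^\perp$ and $\|\delta f\|_{L^2}\lesssim\varpi$, we get for any $\epsilon>0$
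$$
\Big\|\vv^6\int_{h^\perp}\omega P\,dw\Big\|_{L^2}\lesssim\hh^9(\varpi X)^{1-j/k}\big(\|\delta G\|_{L^2}+\varpi\big)^{j/k}\lesssim\hh^9\big(\epsilon\|\delta G\|_{L^2}+C_\epsilon\varpi X\big).
$$
These terms contribute at most $C\epsilon D^2+C_\epsilon S_k^2X^2$ to \eqref{rem}.

In case (III) we have $\vv^6\Theta(f,f')\lesssim\hh^8\vv^{-2}$. By \eqref{radon2}, the contribution to \eqref{rem} is at most $C(D+X)X$. Choosing $\epsilon$ small finishes the proof.
\end{proof}

For the rest of the section $f$ is as in Theorem \ref{thm_bounds}, and $t_1=\min(1,T/2)$. Constants may also depend on the restriction of $f$ to $[0,t_1]$. For $T'\in(t_1,T)$ we put
$$
N=2+\sup_{t\le T'}\|\nabla_vf(t)\|_{L^\infty},\qquad S_*=\sup_{t\le T'}S_k(t).
$$
No constant depends on $T'$.

\begin{lemma}\label{lem_smoothing}
Let $k\ge5$ and $0<s'<s$. Then
$$
N\lesssim S_*^{(3+k/s')/(k-3)},\qquad \sup_{t\le T'}\|f(t)\|_{H^k}\lesssim S_*^{2k+k/s'} .
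$$
\end{lemma}
\begin{proof}
Let $\tau=t_1S_*^{-2}$, and define
$$
Y(t)=1+\sum_{i=1}^3\sum_{j=0}^k\tau^j\|\vv^3\partial_{x_i}^j\partial_{v_i}^{k-j}f(t)\|_{L^2},\qquad Y_*=\sup_{t\le T'}Y(t).
$$
We have $Y\lesssim1$ on $[0,t_1]$. Fix $t_0\in[t_1,T']$ and $i$. Let $I=[t_0-\tau,t_0]$, and for $t_*\in I$ let $Z_{t_*}=\partial_{v_i}+(t-t_*)\partial_{x_i}$.

Consider any $k+1$ points $t_*\in I$ at mutual distance at least $\tau/(2k+1)$. By Vandermonde's determinant, the corresponding operators $Z_{t_*}^k$ and the operators $\tau^j\partial_{x_i}^j\partial_{v_i}^{k-j}$ are linear combinations of one another, with coefficients bounded for $t\in I$. Since $\tau S_*^2\le1$, Lemma \ref{lem_Z} and the lower bound in \eqref{potential} give
$$
\int_I\|\partial_{v_i}^kf\|_{L^2_xH^s_v}^2\,dt\lesssim Y_*^2 .
$$
Divide $I$ into $2k+1$ equal intervals. In every other one, choose a time $t_*$ at which $A:=\|\partial_{v_i}^kf(t_*)\|_{L^2_xH^s_v}\lesssim S_*Y_*$.

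Let $f_j$, $j\ge1$, be the Littlewood-Paley pieces of $\partial_{v_i}^kf(t_*)$ in the variable $v_i$. They satisfy $\|f_j\|_{L^2}\lesssim2^{-js}A$. By \eqref{standing}, they also satisfy $\|\vv^mf_j\|_{L^2}\lesssim_m2^{jk}$, and the low frequencies are bounded in every weighted norm. With $\beta=k/(k+s')$, H\"older's inequality gives $\|\vv^3f_j\|_{L^2}\lesssim2^{-j\beta(s-s')}A^\beta$. Hence
$$
\|\vv^3\partial_{v_i}^kf(t_*)\|_{L^2}\lesssim(S_*Y_*)^\beta .
$$
At time $t_*$ we have $Z_{t_*}=\partial_{v_i}$. Lemma \ref{lem_Z} on $[t_*,t_0]$ therefore gives $\|\vv^3Z_{t_*}^kf(t_0)\|_{L^2}\lesssim(S_*Y_*)^\beta$. Combining the $k+1$ chosen times, we get $Y(t_0)\lesssim(S_*Y_*)^\beta$. It follows that $Y_*\lesssim S_*^{k/s'}$.

The bound in $H^k$ follows from $\|f\|_{H^k}\lesssim\tau^{-k}Y$. In the variables $(x/\tau,v)$, the $H^k$ norm of $f$ is at most $C\tau^{-3/2}Y$. The Gagliardo-Nirenberg inequality on unit cubes of $\R^6$, together with $f\le1$, gives $N\lesssim(\tau^{-3/2}Y_*)^{1/(k-3)}$.
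\end{proof}

\subsection{A gain from the H\"older estimate}\label{sec_holder}
We use the following special case of \cite[Theorem 1.5]{IS20}. For a unit vector $e$, let $\mathcal C_e=\{h:|h\cdot e|\le|h-(h\cdot e)e|\}$.

\begin{theorem}[Imbert and Silvestre]\label{thm_IS}
Let $\mathcal K(t,x,v,v')$ be measurable and symmetric in $(v,v')$. Assume that for some $e$ and some $c_1,C_1>0$,
$$
c_1\mathbf 1_{\mathcal C_e}(v'-v)\,|v'-v|^{-3-2s}\le\mathcal K\le C_1|v'-v|^{-3-2s}.
$$
Let $f$ be smooth and bounded, and let $\cT f=\int(f'-f)\mathcal K\,dv'+H$ in $(-1,0]\times B_1\times B_1$. Then
$$
\|f\|_{C^\alpha((-1/2,0]\times B_{1/2}\times B_{1/2})}\le C\big(\|f\|_{L^\infty}+\|H\|_{L^\infty}\big),
$$
where $\alpha>0$ and $C$ depend only on $s$, $c_1$ and $C_1$.
\end{theorem}

For such kernels the cancellation conditions of \cite{IS20} hold by symmetry. The coercivity condition follows from Plancherel's theorem, and the upper bounds and the nondegeneracy condition are immediate. We may assume that $\alpha<s$.

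\begin{lemma}\label{lem_gain}
There is $\epsilon_0\in(0,s)$, independent of $k$ and $T'$, such that $S_*\le C_kN^{s-\epsilon_0}$.
\end{lemma}
\begin{proof}
We write $\cT f=\int\delta f\,K\,dh+H$, where
$$
H=2f(1-f)\int K_a\,dh+(1-2f)\int\delta f\,K_a\,dh .
$$

\emph{The source.} Interpolating $|\delta f|\le N|h|$ with \eqref{standing} gives $|I_f|\lesssim_\beta\min(1,N|h|)^\beta$ for $|h|\le1$ and every $\beta<1$. We combine this with \eqref{radon1}. For some $\epsilon_1\in(0,s)$ and all $r\le h_0$, we obtain $\int_{\Sp}|I_f(v,r\sigma)|\,d\sigma\lesssim r^{\epsilon_1}\min(1,Nr)^s$. Therefore
\begin{equation}\label{source}
\|H\|_{L^\infty}\lesssim1+\int_0^{1}r^{-1-2s+\epsilon_1}\min(1,Nr)^{1+s}\,dr\lesssim N^{2s-\epsilon_1}.
\end{equation}

\emph{Change of variables.} Fix $(t_0,x_0,v_0)$ with $t_1\le t_0\le T'$. Let $r=N^{-1+\epsilon_1/(2s)}\le N^{-1/2}$, and suppose for the moment that
\begin{equation}\label{admissible}
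r\le h_1,\qquad r^{2s}\brak{v_0}\le t_1 .
\end{equation}
Let $P=(\mathrm{Id}+v_0\otimes v_0)^{-1/2}$. Then $\det P=\brak{v_0}^{-1}$ and $|P^{-1}h|=|h|\brak{\hat h\cdot v_0}$. Introduce new variables by
$$
t=t_0+r^{2s}\brak{v_0}\tilde t,\qquad x=x_0+(t-t_0)v_0+r^{1+2s}\brak{v_0}P\tilde x,\qquad v=v_0+rP\tilde v .
$$
The equation keeps its form, with kernel $\tilde K=r^{3+2s}K$ and source $r^{2s}\brak{v_0}H$. By \eqref{source}, the new source is at most $C\brak{v_0}$.

Let $|\tilde v|\le2$ and $h=rP\tilde h$. By \eqref{standing} we have $\cR f(\sigma,p)\lesssim\brak{p}^{-5}$. Hence $K\lesssim b\hh^5\brak{\hat h\cdot v_0}^{-5}$, and so $\tilde K\lesssim|\tilde h|^{-3-2s}$.

Let $e$ be the direction of $v_0$, chosen arbitrarily if $v_0=0$. If $\tilde h\in\mathcal C_e$, then $|\hat h\cdot v_0|\le1$, and so $|\hat h\cdot v|\le3$. If also $|\tilde h|\le1$, then \eqref{cone} gives $\tilde K\gtrsim|\tilde h|^{-3-2s}$.

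Define $\mathcal K=\tilde K$ when $\tilde v,\tilde v'\in B_2$ and $|\tilde h|\le1$, and $\mathcal K=|\tilde h|^{-3-2s}$ otherwise. For $\tilde v\in B_1$, replacing $\tilde K$ by $\mathcal K$ changes the source by a bounded function. Theorem \ref{thm_IS} now applies, with constants independent of $(t_0,x_0,v_0)$ and $r$. At that point it gives
\begin{equation}\label{holder}
|\delta f|\lesssim\brak{v_0}\big(\brak{v_0}|h|/r\big)^\alpha .
\end{equation}
When $|P^{-1}h|\ge r/2$, this inequality follows instead from $|\delta f|\le1$.

\emph{Conclusion.} Let $\epsilon_2=\alpha\epsilon_1/(6s)$, so that $\epsilon_2<\alpha<s$. We claim that for $t\le T'$, all $(x,v)$ and $|h|\le1$,
\begin{equation}\label{modulus}
|\delta f|\lesssim\min\big(N^{-\epsilon_2}(N|h|)^\alpha,\ N|h|\big).
\end{equation}
This is clear if $t\le t_1$ or if $N$ is bounded by a fixed constant, since then $|\delta f|\lesssim|h|$. Otherwise, if $\vv\le N^{\epsilon_2}$, then \eqref{admissible} holds with $v_0=v$, and \eqref{holder} gives the claim. If $\vv>N^{\epsilon_2}$, we use $|\delta f|\le(N|h|)^\alpha(f+f')^{1-\alpha}$ and \eqref{standing}.

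Take $\beta=(1+s)/2$. By \eqref{standing}, for $|h|\le1$ the modulus $\varpi(h)$ is at most $C_k$ times the right side of \eqref{modulus} raised to the power $\beta$. For $|h|>1$ we have $\varpi\lesssim\hh^{9k}$. Since $\alpha\beta<s<\beta$,
$$
S_k^2\lesssim_k1+N^{2s}\int_0^\infty y^{-1-2s}\min\big(N^{-\epsilon_2}y^\alpha,y\big)^{2\beta}\,dy\lesssim1+N^{2s-2\epsilon_2(\beta-s)} .
$$
This proves the lemma with $\epsilon_0=\epsilon_2(\beta-s)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_reg}]
Let $s'=s-\epsilon_0/2$. Choose $k$ so large that $(s-\epsilon_0)(3+k/s')<k-3$. Lemmas \ref{lem_smoothing} and \ref{lem_gain} give $N\lesssim N^{\beta}$ for some $\beta<1$. Hence $N$ is bounded independently of $T'$. The same two lemmas then bound $f$ in $H^k$ for every $k$. Interpolation with the decay in \eqref{standing} bounds every seminorm of $\cS$.
\end{proof}

\section{Existence and uniqueness}\label{sec_ex}
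\begin{lemma}[Local existence]\label{lem_local}
If $f_{in}\in\cS$ and $0<f_{in}<1$, there is a solution on some interval $[0,T_0]$ with $f(0)=f_{in}$.
\end{lemma}
\begin{proof}
Write $Q_\nu(f)=(1-f)Q^+[f]-fQ^-[f]$, where
$$
Q^+[f]=\int_{|h|>\nu}b\int_{h^\perp}\omega f'f_*'(1-f_*)\,dw\,dh,\qquad Q^-[f]=\int_{|h|>\nu}b\int_{h^\perp}\omega f_*(1-f')(1-f_*')\,dw\,dh .
$$
Both are nonnegative when $0\le f\le1$. Hence the iteration $\cT f^{n+1}=(1-f^{n+1})Q^+[f^n]-f^{n+1}Q^-[f^n]$ preserves the Pauli bound. For fixed $\nu$ it is a contraction, on a short time interval, in the norm $\|\vv^3f\|_{L^\infty}$. Higher weighted norms satisfy linear integral inequalities, by induction on the number of derivatives. So the equation with $Q_\nu$ has a solution $f_\nu$ with values in $\cS$, which persists as long as $\|\vv^3f_\nu\|_{L^\infty}$ stays bounded.

Let $c_0=\min_{|v|\le5}f_{in}$, and let $M$ be a constant to be chosen. Consider the largest subinterval of $[0,1]$, starting at $0$, on which
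\begin{equation}\label{bootstrap}
\|f_\nu\|_{C^2_{x,v}}\le M,\qquad f_\nu\ge c_0/2\ \text{ for }|v|\le5 .
\end{equation}
The weighted $L^2$ bounds of Proposition \ref{prop_moments} and the Lipschitz bound in \eqref{bootstrap} give pointwise decay of every order. Thus \eqref{standing} holds, with constants that depend on $M$ but not on $\nu$.

By interpolation, $\varpi(h)\le C(k,M)|h|^{(1+s)/2}$ for $|h|\le1$. Hence $S_k\le C(k,M)$. Lemma \ref{lem_Z}, applied to $\partial_{x_i}$ and to $\partial_{v_i}+t\partial_{x_i}$, gives
$$
\|f_\nu(t)\|_{H^k}\le C_ke^{C(k,M)t},
$$
where $C_k$ depends only on $k$ and $f_{in}$. In the same way, \eqref{regular} gives $|\partial_tf_\nu|\le C(M)$ for $|v|\le5$.

Since $H^6\subset C^2$ in dimension six, we can choose $M$, and then $T_0>0$, so that the inequalities \eqref{bootstrap} remain strict on $[0,T_0]$ for all $\nu$. On this interval $f_\nu$ and $\partial_tf_\nu$ are bounded in $\cS$. A subsequence converges in $C([0,T_0];\cS)$ as $\nu\to0$, and the limit is a solution.
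\end{proof}

\begin{lemma}[Uniqueness]\label{lem_unique}
Two solutions $f,\tilde f$ on $[0,T]$ with the same datum $0<f_{in}<1$ coincide.
\end{lemma}
\begin{proof}
Let $G=f-\tilde f$ and $g=\frac12(f+\tilde f)$. Freeze the kernels $K,K_a$ of $f$, which satisfies \eqref{standing} by Theorem \ref{thm_bounds}. Since $\cQ$ is quadratic, $\cQ(f)-\cQ(\tilde f)=\cL_{g,0}G$. Hence $\cT G=\cL_{g,0}G+\frac12\int b\int_{h^\perp}\omega P\,dw\,dh$, with
$$
P=\delta\tilde f\,\big(\Theta(f_*,f_*')-\Theta(\tilde f_*,\tilde f_*')\big)+(G_*'-G_*)\,\Theta(\tilde f,\tilde f').
$$
The first term is at most $|\delta\tilde f|(|G_*|+|G_*'|)$, and it is estimated like (I) with $j=0$ in Lemma \ref{lem_Z}. The second term is of type (III). In both estimates $X$ can be replaced by $\|\vv^3G\|_{L^2}$. Since $f$ and $\tilde f$ are bounded in $\cS$, we obtain $\frac d{dt}\|\vv^3G\|_{L^2}^2\le C\|\vv^3G\|_{L^2}^2$. Thus $G=0$.
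\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By Lemmas \ref{lem_local} and \ref{lem_unique}, there is a unique maximal solution on an interval $[0,T)$. Suppose that $T<\infty$. By Proposition \ref{prop_reg}, $f$ is bounded in $\cS$ on $[0,T)$, and then so is $\partial_tf$. Hence $f(t)$ converges in $\cS$ as $t\to T$. By Theorem \ref{thm_bounds} the limit takes values in $(0,1)$. Lemma \ref{lem_local} then continues the solution beyond $T$, a contradiction.

So $T=\infty$, and Theorem \ref{thm_bounds} gives $0<f<1$ at all times. Since $Q$ is a continuous polynomial map on $\cS$, the equation shows inductively that $f\in C^\infty([0,\infty);\cS)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Alex} R. Alexandre, On some related non homogeneous 3D Boltzmann models in the non cutoff case, \emph{J. Math. Kyoto Univ.} 40 (2000).
\bibitem{ADVW} R. Alexandre, L. Desvillettes, C. Villani and B. Wennberg, Entropy dissipation and long-range interactions, \emph{Arch. Ration. Mech. Anal.} 152 (2000).
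\bibitem{AMSY} R. Alonso, Y. Morimoto, W. Sun and T. Yang, De Giorgi argument for weighted $L^2\cap L^\infty$ solutions to the non-cutoff Boltzmann equation, \emph{J. Stat. Phys.} 190 (2023).
\bibitem{BCEP} D. Benedetto, F. Castella, R. Esposito and M. Pulvirenti, On the weak-coupling limit for bosons and fermions, \emph{Math. Models Methods Appl. Sci.} 15 (2005).
\bibitem{CLN} S. Chaturvedi, J. Luk and T. Nguyen, The Vlasov-Poisson-Landau system in the weakly collisional regime, \emph{J. Amer. Math. Soc.} 36 (2023).
\bibitem{DLM} R. DiPerna, P.-L. Lions and Y. Meyer, $L^p$ regularity of velocity averages, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 8 (1991).
\bibitem{Dol} J. Dolbeault, Kinetic models and quantum effects: a modified Boltzmann equation for Fermi-Dirac particles, \emph{Arch. Ration. Mech. Anal.} 127 (1994).
\bibitem{ESY} L. Erd\H{o}s, M. Salmhofer and H.-T. Yau, On the quantum Boltzmann equation, \emph{J. Stat. Phys.} 116 (2004).
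\bibitem{GGZ} W. Golding, M. P. Gualdani and N. Zamponi, Existence of smooth solutions to the Landau-Fermi-Dirac equation with Coulomb potential, \emph{Commun. Math. Sci.} 20 (2022).
\bibitem{GH} W. Golding and C. Henderson, Global smooth solutions to the inhomogeneous Landau-Fermi-Dirac equation, arXiv:2608.31071.
\bibitem{GHS} W. Golding, C. Henderson and L. Silvestre, Pointwise bounds and obstructions to blowup for the Landau and Boltzmann equations, arXiv:2605.20426.
\bibitem{GIMV} F. Golse, C. Imbert, C. Mouhot and A. Vasseur, Harnack inequality for kinetic Fokker-Planck equations with rough coefficients and application to the Landau equation, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 19 (2019).
\bibitem{GS} P. Gressman and R. Strain, Global classical solutions of the Boltzmann equation without angular cut-off, \emph{J. Amer. Math. Soc.} 24 (2011).
\bibitem{HLP} L.-B. He, X. Lu and M. Pulvirenti, On semi-classical limit of spatially homogeneous quantum Boltzmann equation: weak convergence, \emph{Comm. Math. Phys.} 386 (2021).
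\bibitem{IS20} C. Imbert and L. Silvestre, The weak Harnack inequality for the Boltzmann equation without cut-off, \emph{J. Eur. Math. Soc.} 22 (2020).
\bibitem{IS22} C. Imbert and L. Silvestre, Global regularity estimates for the Boltzmann equation without cut-off, \emph{J. Amer. Math. Soc.} 35 (2022).
\bibitem{ISV} C. Imbert, L. Silvestre and C. Villani, On the monotonicity of the Fisher information for the Boltzmann equation, arXiv:2409.01183.
\bibitem{Lions} P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications III, \emph{J. Math. Kyoto Univ.} 34 (1994).
\bibitem{Lu} X. Lu, On the Boltzmann equation for Fermi-Dirac particles with very soft potentials: global existence of weak solutions, \emph{J. Differential Equations} 245 (2008).
\bibitem{LW} X. Lu and B. Wennberg, On stability and strong convergence for the spatially homogeneous Boltzmann equation for Fermi-Dirac particles, \emph{Arch. Ration. Mech. Anal.} 168 (2003).
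\bibitem{OW} Z. Ouyang and L. Wu, On the quantum Boltzmann equation near Maxwellian and vacuum, \emph{J. Differential Equations} 316 (2022).
\bibitem{Sil} L. Silvestre, A new regularization mechanism for the Boltzmann equation without cut-off, \emph{Comm. Math. Phys.} 348 (2016).
\end{thebibliography}
\end{document}
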